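\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\Op}{Op}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}

\title[A Weyl law for resonances]{Singularities and a Weyl law for resonances of Schr\"odinger operators in two dimensions}
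\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Weyl law for the resonances of a planar Schr\"odinger operator in logarithmic neighborhoods of the real axis. The potential is real and compactly supported, and it or one of its derivatives jumps across the boundary of a smooth strictly convex domain. It is smooth outside the domain, and in the interior it may be any bounded function. No symmetry, analyticity or genericity is assumed. As the neighborhood widens, the density of resonances tends to the Weyl constant of the domain, and we find the next term. For uncountably many neighborhoods we compute the density exactly in terms of billiard caustics. The main step is a polynomial bound on the inverse of the scattering matrix along certain logarithmic curves.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}
Our subject is the number of resonances that the singularities of a potential create near the real axis. For $V\in L^\infty_c(\R)$, Christiansen and Cunningham \cite{CC} showed that the resonances in the right half-plane lying above a curve $\{\im\lambda=-M\log(1+|\lambda|)\}$ have upper linear density at most $\pi^{-1}|\ch\sing\supp V|$. Extending \cite[Theorem 6]{Zw87}, they also showed that for large $M$ this density is attained by a natural class of potentials with singularities of finite order at the two ends of the singular support. The constant is the one in Weyl's law for the interval $\ch\sing\supp V$.

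In higher dimensions, asymptotic formulas are known for radial potentials and for generic or random members of certain families. Here we prove a Weyl law in the plane for every potential in the following class. Throughout, $\Omega\subset\R^2$ is a bounded convex domain whose boundary is $C^\infty$ and has curvature $\kappa>0$. Its area and perimeter are $|\Omega|$ and $|\partial\Omega|$.

\begin{definition}\label{d:V}
Let $k\ge0$ be an integer. We write $V\in\mathcal V_k(\Omega)$ if $V\in L^\infty_c(\R^2;\R)$ and there are $V_0,V_2\in C_c^\infty(\R^2;\R)$ and a compact set $\Omega_0\subset\Omega$ such that:
\begin{enumerate}
\item[(i)] $V=V_0$ outside $\Omega$, and $V=V_2$ on $\Omega\setminus\Omega_0$;
\item[(ii)] the normal derivatives $\partial_\nu^j(V_2-V_0)$ vanish on $\partial\Omega$ for $j<k$, and $\partial_\nu^k(V_2-V_0)$ vanishes nowhere on $\partial\Omega$.
\end{enumerate}
\end{definition}

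Thus $\ch\sing\supp V=\overline\Omega$, and nothing but boundedness is required on $\Omega_0$. The indicator function of $\Omega$ belongs to $\mathcal V_0(\Omega)$.

We continue the resolvent $R_V(\lambda)=(-\Delta+V-\lambda^2)^{-1}$ from the upper half-plane across the positive real axis. Let $n_V(M;r)$ be the number of its poles, with multiplicity, which satisfy
\[
\re\lambda>1,\qquad 0>\im\lambda>-M\log(1+|\lambda|),\qquad|\lambda|\le r .
\]

\begin{theorem}\label{t:weyl}
Let $V\in\mathcal V_k(\Omega)$ and put $\Lambda=\int_{\partial\Omega}\kappa^{2/3}ds$. As $M\to\infty$, both $\liminf_{r\to\infty}r^{-2}n_V(M;r)$ and $\limsup_{r\to\infty}r^{-2}n_V(M;r)$ are equal to
\[
\frac{|\Omega|}{4\pi}-\frac{(k+2)^3\Lambda^3}{48\pi^2|\partial\Omega|^2}\,\frac1{M^3}+o(M^{-3}).
\]
\end{theorem}

The leading term is the Weyl constant of $\ch\sing\supp V$, as in dimension one. In particular every $V\in\mathcal V_k(\Omega)$ has at least $(|\Omega|/4\pi-o(1))r^2$ resonances of modulus at most $r$ next to the positive real axis. The order $r^2$ is the largest possible \cite{Vo}.

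For many values of $M$ the limit in $r$ exists and can be computed. By a theorem of Lazutkin, recalled in Section \ref{s:kam}, the billiard in $\Omega$ has a smooth caustic for each rotation number $\alpha$ in a set $\cD$ which has density one at $0$. Let $L_\alpha$ be the mean length of the chords along an orbit tangent to this caustic, and let $\A_\alpha$ be the set of oriented lines that cross the caustic. Write $\ell(\rho)$ for the length of the chord cut by $\Omega$ on a line $\rho$. Let $d\rho$ be the invariant measure on oriented lines, for which $\int\ell\,d\rho=2\pi|\Omega|$.

\begin{theorem}\label{t:exact}
Let $V\in\mathcal V_k(\Omega)$. For all but countably many sufficiently small $\alpha\in\cD$,
\[
n_V\Big(\frac{k+2}{L_\alpha};r\Big)=\frac{r^2}{8\pi^2}\int_{\A_\alpha}\ell\,d\rho+o(r^2)\qquad\text{as }r\to\infty .
\]
\end{theorem}

A wave inside $\Omega$ loses a factor of about $|\lambda|^{-k-2}$ at each reflection. An orbit with mean chord $L$ should therefore produce resonances with $\im\lambda\approx-(k+2)L^{-1}\log|\lambda|$. Theorem \ref{t:exact} shows that this rule, combined with phase space volume, gives the correct count.

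Theorem \ref{t:weyl} also has a consequence for the inverse problem.

\begin{corollary}\label{c:inv}
The resonances of $V\in\mathcal V_k(\Omega)$ determine $|\Omega|$ and $(k+2)^3\Lambda^3|\partial\Omega|^{-2}$. If $V\in\mathcal V_k(\Omega)$ and $\tilde V\in\mathcal V_k(\tilde\Omega)$ have the same resonances and $\Omega$ is a disk, then $\tilde\Omega$ is a disk of the same radius.
\end{corollary}

These results cannot follow from the size of the reflection coefficient alone. For the complex potential $e^{i\arg x}1_{|x|<1}$, one of Christiansen's examples \cite{Ch06}, that size is the same as for $1_{|x|<1}$. Yet the scattering determinant is identically $1$.

\subsection{Overview and additional connections to previous work}
We study resonances as reflections of the zeros of $\det S(\lambda)$ in the upper half-plane, where $S$ is the scattering matrix. Section \ref{sec:prelim} collects facts about $S$ and about the billiard. In Section \ref{s:par} we show that along logarithmic curves $S$ is essentially the identity plus one Fourier integral operator, which describes reflection at $\partial\Omega$. That operator is large on some billiard orbits and small on others. It is far from normal, and the difficulty is to rule out cancellation in the determinant where the two terms have the same size.

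We do this in Section \ref{s:inv}. We choose the logarithmic curve so that the two terms balance exactly on the orbits tangent to a caustic. These orbits form two invariant circles, which separate phase space. An approximate null vector of $S^*$ must concentrate on the circles, and a commutator estimate confines it to a small number of Fourier modes. For most values of $\re\lambda$ none of these modes is in resonance. The outcome is a polynomial bound on $S^{-1}$. Section \ref{s:det} uses it to find the size of $\det S$, and Section \ref{s:count} counts the zeros.

For radial potentials in odd dimensions, asymptotics are due to Zworski \cite{Zw89}; see also Stefanov \cite{St}. Generic and random potentials are treated in \cite{Ch12,DV,Sj14,Cu1}. In even dimensions the counting function is known to have maximal order of growth for generic potentials \cite{CH10} and for potentials of one sign \cite{Ch13}. These results do not give asymptotics or locate the resonances. Cunningham \cite{Cu2} relates the number of resonances in logarithmic regions, in odd dimensions, to the growth of $\det S$ along logarithmic curves, and computes that growth for certain potentials on the line. Section \ref{s:count} uses a Jensen-type formula in the spirit of \cite{CC,Cu2}.

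The link between resonance widths and averages of reflection coefficients along billiard orbits has been used to prove resonance-free regions by Galkowski \cite{Ga} and, for conormal potentials, by Gannot and Wunsch \cite{GW}. Cardoso, Popov and Vodev \cite{CPV} obtained a Weyl law for strictly convex transparent obstacles, whose resonances near the real axis are separated from the others by a resonance-free region. In our problem the depth predicted above tends to infinity as the orbits approach glancing, so there is no such separation to exploit. The use of weights to average a damping term goes back to Sj\"ostrand \cite{Sj00}. The idea of cutting a non-self-adjoint spectrum at Diophantine tori is due to Hitrik and Sj\"ostrand \cite{HS}, who applied it to analytic semiclassical operators in two dimensions.

Our method needs invariant sets that separate phase space. It does not settle the corresponding problem in dimensions three and higher.

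\section{Preliminaries}\label{sec:prelim}
\subsection{The scattering matrix}
Write $\omega=\omega(\phi)=(\cos\phi,\sin\phi)$, and set
\[
\cE g(x)=\int_0^{2\pi}e^{i\lambda x\cdot\omega}g(\phi)\,d\phi,\qquad \cE'F(\phi)=\int e^{-i\lambda x\cdot\omega}F(x)\,dx .
\]
The scattering matrix is the operator on $L^2(S^1)$ given by
\begin{equation}\label{eq:S}
S(\lambda)=I+\frac1{4\pi i}\cE'\big(V-VR_V(\lambda)V\big)\cE .
\end{equation}
For $\re\lambda>1$ and $\im\lambda>0$, the order of vanishing of $\det S$ at $\lambda$ is the multiplicity of $\bar\lambda$ as a resonance; see \cite{PZ,CH16}.

\begin{lemma}\label{l:apriori}
Let $\lambda=t+iy$ with $0\le y\le M\log t$ and $t$ large. Then
\[
\|S-I\|\le Ct^{-1}e^{Cy},\qquad \|S-I\|_{\rm tr}\le Ce^{Cy}.
\]
If $\Pi$ projects onto the Fourier modes $|n|\le Ct$, then $S-I-\Pi(S-I)\Pi$ has trace norm $O(t^{-\infty})$. Consequently $\log|\det S|\le C_Mt\log t$.
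\end{lemma}
\begin{proof}
On a fixed disk, $\cE$ and $\cE'$ have norm $O(t^{-1/2}e^{Cy})$ and Hilbert--Schmidt norm $O(e^{Cy})$. The cutoff free resolvent has norm $O(1/t)$, so the same holds for $VR_VV$. The statement about $\Pi$ follows from the bound $|J_n(z)|\le|z/2|^{|n|}e^{|\im z|}/|n|!$ for Bessel functions.
\end{proof}

\subsection{The billiard map}
We place the origin in $\Omega$. We identify $\rho=(\phi,p)\in T^*S^1$ with the oriented line $\{x:x_1\sin\phi-x_2\cos\phi=p\}$ of direction $\omega(\phi)$, so that $d\rho=d\phi\,dp$. The lines meeting $\Omega$ form an open annulus $\A$. For $\rho\in\overline\A$, let $\tau_-(\rho)\le\tau_+(\rho)$ be the values of $x\cdot\omega$ at the points where $\rho$ enters and leaves $\overline\Omega$. Then $\ell=\tau_+-\tau_-$.

The billiard map $\beta:\A\to\A$ reflects a line at its exit point. If $\beta(\phi,p)=(\phi_1,p_1)$, the reflection takes place at an angle $\theta\in(0,\pi)$ with the boundary, and $\phi_1-\phi=2\theta$. Put
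\[
\cH(\phi,\phi_1)=\max_{x\in\overline\Omega}\ x\cdot\big(\omega(\phi)-\omega(\phi_1)\big)>0 .
\]
The maximum is attained at the point of reflection, and differentiation gives
\begin{equation}\label{eq:gen}
p=-\partial_\phi\cH,\qquad p_1=\partial_{\phi_1}\cH,\qquad\partial_\phi\partial_{\phi_1}\cH=\frac{\sin\theta}{2\kappa}.
\end{equation}
This is the generating function of \cite{BM}. Regarded as a function of $\rho=(\phi,p)$, it satisfies
\begin{equation}\label{eq:Htau}
\cH=\tau_+-\tau_-\circ\beta=\ell+\tau_--\tau_-\circ\beta .
\end{equation}

\subsection{Invariant circles}\label{s:kam}
We use Lazutkin's theorem \cite{La} in its $C^\infty$ form, for which see \cite{KP}.

\begin{theorem}[Lazutkin]\label{t:kam}
There is a set $\cD\subset(0,1)$, of Lebesgue density one at $0$, with the following properties. For $\alpha\in\cD$ the number $\alpha/2\pi$ is Diophantine. There is a smooth diffeomorphism $\varphi_\alpha:\partial\Omega\to\R/2\pi\mathbb Z$ such that the lines from $\varphi_\alpha^{-1}(u)$ to $\varphi_\alpha^{-1}(u+\alpha)$ form a $\beta$-invariant circle $\Gamma_\alpha^+$. As $\alpha\to0$ in $\cD$, $d\varphi_\alpha/ds\to2\pi\Lambda^{-1}\kappa^{2/3}$ uniformly.
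\end{theorem}

Reversing the lines gives a second invariant circle $\Gamma_\alpha^-$. The set $\A_\alpha$ is the open annulus between $\Gamma_\alpha^-$ and $\Gamma_\alpha^+$, and it increases to $\A$ as $\alpha$ decreases to $0$. The mean of $\ell$ over either circle, with respect to its invariant measure, is $L_\alpha$. The mean arc between consecutive reflections is $\alpha|\partial\Omega|/2\pi$, so
\begin{equation}\label{eq:Lalpha}
L_\alpha\sim\alpha|\partial\Omega|/2\pi\qquad\text{as }\alpha\to0 .
\end{equation}

We fix a small $\alpha_*\in\cD$. Lines in $\A_{\alpha_*}$ are called \emph{deep}, and the other lines of $\A$ are called \emph{shallow}. We take $\alpha_*$ so small that the shallow lines avoid $\Omega_0$ and that Lemma \ref{l:sign} below holds. Then we fix $\delta>0$ such that $3\delta$ is less than $\operatorname{dist}(\Omega_0,\partial\Omega)$ and less than the length of every deep chord. From now on $\alpha\in\cD$ satisfies $\alpha<\alpha_*$ and $L:=L_\alpha<\delta$.

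The shallow lines form two invariant strips. We describe the one containing $\Gamma_\alpha^+$; the other is reduced to it by a reflection of the plane. By Theorem \ref{t:kam}, the direction of a line of $\Gamma_\alpha^+$ converges in $C^1$, as $\alpha\to0$, to the direction of the tangent at its entry point. Hence $\Gamma_\alpha^+$ is a smooth graph $p=p_\alpha(\phi)$. The value of $\varphi_\alpha$ at the entry point is a function $\varphi(\phi)$, with $\varphi'$ bounded below independently of $\alpha$. Write
\[
p_\alpha(\phi)\,d\phi=c\,d\varphi+dG(\phi),\qquad \eta=\frac{p_\alpha(\phi)-p}{\varphi'(\phi)},
\]
where $c$ is a constant and $G\in C^\infty(S^1)$. As $\alpha\to0$ we have $c\to|\partial\Omega|/2\pi$. The coordinates $(\varphi,c-\eta)$ are symplectic, $\Gamma_\alpha^+=\{\eta=0\}$, and $\eta>0$ on the side of $\A_\alpha$.

Define a bounded function $\gamma$ on $\A$ to be $G(\phi)$ on this strip, its counterpart on the other strip, and $-\tau_-$ on the deep lines. Set
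\begin{equation}\label{eq:m}
m=\cH-L+\gamma-\gamma\circ\beta .
\end{equation}
By \eqref{eq:Htau}, $m=\ell-L>0$ on the deep lines, and
\begin{equation}\label{eq:mean}
\int_Zm\,d\rho=\int_Z(\ell-L)\,d\rho\qquad\text{for every invariant set }Z\subset\A .
\end{equation}

\begin{lemma}\label{l:sign}
If $\alpha_*$ is small enough, the following hold on each shallow strip.
\begin{enumerate}
\item[(i)] The function $m/\eta$ is smooth and is bounded below by a positive constant. In particular $m>0$ on $\A_\alpha$ and $m<0$ on $\A\setminus\overline{\A_\alpha}$.
\item[(ii)] If $\eta(\rho)\ne0$, then $\sum_{n\ge0}|m(\beta^n\rho)|=\sum_{n\ge0}|m(\beta^{-n}\rho)|=\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\tilde\cH=\cH(\phi,\phi_1)+G(\phi)-G(\phi_1)$, so that $m=\tilde\cH-L$. Along $\Gamma_\alpha^+$, \eqref{eq:gen} gives $d\tilde\cH=c\,d\varphi(\phi_1)-c\,d\varphi(\phi)=0$. So $\tilde\cH$ equals its mean value $L$ there. Next,
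\[
\partial_{\phi_1}\tilde\cH=p_1-p_\alpha(\phi_1)+c\,\varphi'(\phi_1).
\]
The last term is bounded below uniformly in $\alpha$, and $|p_1-p_\alpha(\phi_1)|$ is at most the width of the strip. Thus $\partial_{\phi_1}\tilde\cH$ is bounded below by a positive constant when $\alpha_*$ is small. At fixed $\phi$ we have $\partial\phi_1/\partial p=-2\kappa/\sin\theta$. Hence $-\partial_pm$ is bounded below by a positive constant, which proves (i).

The map $\beta$ preserves area and rotates the circle $\eta=0$ rigidly, so $\eta\circ\beta=\eta(1+O(\eta))$ near that circle. If one of the sums in (ii) were finite, the values $\eta_n$ of $\eta$ along that half-orbit would be summable. The product of the factors $1+O(\eta_n)$ would then converge, and $\eta_n$ would have a nonzero limit. This is a contradiction.
\end{proof}

\subsection{Semiclassical conventions}
In Sections \ref{s:par}--\ref{s:det} we write $\lambda=t+iy$ and $h=1/t$, and $y/\log t$ stays in a compact subset of $(0,\infty)$. Functions may depend on $h$, and are bounded by a power of $1/h$. We use semiclassical wavefront sets $\WF$, a self-adjoint quantization $\Op$ on $S^1$, and Fourier integral operators as in \cite{Zw12}.

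We say that such an operator has \emph{size} $e^{y\sigma}$, where $\sigma$ is a smooth real function on its canonical graph, if its normalized amplitude is $e^{y\sigma}(a_0+a_1)$. Here $a_0$ is independent of $h$, up to a factor of modulus one, and each derivative of $a_1$ is $O(hy^N)$ for some $N$. The operator is elliptic where $a_0\ne0$. Differentiating $e^{y\sigma}$ costs only a power of $y=O(\log(1/h))$, so the usual calculus applies. Sizes multiply under composition, and an operator of size $e^{y\sigma}$ has norm $O(e^{y\sup\sigma})$. An elliptic one has a microlocal inverse of size $e^{-y\sigma}$.

For real $g\in C_c^\infty(T^*S^1)$ we put $W_g=\exp(y\Op(g))$. This is an elliptic pseudodifferential operator of size $e^{yg}$, and
\begin{equation}\label{eq:detW}
\log\det W_g=\frac{y}{2\pi h}\Big(\int g\,d\rho+o(1)\Big).
\end{equation}

\section{The scattering matrix along logarithmic curves}\label{s:par}
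\subsection{Preliminary results for smooth potentials}
For real $U\in C_c^\infty(\R^2)$, solve the transport equations
\[
b_0=1,\qquad 2i\,\omega\cdot\nabla b_j=(U-\Delta)b_{j-1},
\]
with $b_j=0$ for $j\ge1$ when $x\cdot\omega\ll0$. Let $b\sim\sum\lambda^{-j}b_j$, and let $\cE_U$ have kernel $e^{i\lambda x\cdot\omega}b(x,\omega)$. Then $(-\Delta+U-\lambda^2)\cE_U=O(h^\infty)$ on compact sets.

The function $e^{i\lambda x\cdot\omega}(b-1)$ is supported in a half-strip along which it decays like $e^{-y|x|}$. Cutting it off at radius $R$ produces an error $O(h^{-C}e^{-yR})$, with $C$ independent of $R$. Since $\|R_U(\lambda)\|_{L^2\to L^2}\le h$ and $R$ is arbitrary, the kernel of $\cE_U$ equals the distorted plane wave for $U$ on compact sets, modulo $O(h^\infty)$.

We write $\cE_0=\cE_{V_0}$, and we let $\cE_0'$ be the operator from $\R^2$ to $S^1$ with kernel $e^{-i\lambda x\cdot\omega}b(x,-\omega)$, for $U=V_0$. Let $S_0$ be the scattering matrix of $V_0$. The kernel of $S_0-I$ is $(4\pi i)^{-1}\int e^{i\lambda x\cdot(\omega-\omega')}V_0b\,dx+O(h^\infty)$. So $S_0$ is a pseudodifferential operator of size $1$ with principal symbol $1$.

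\begin{lemma}\label{l:herg}
Let $X\subset\R^2$ be compact, let $\varepsilon>0$, and let $\WF(w)$ lie in a compact set $Z$. Put $\sigma_\pm=\sup\{g(\rho)\pm x\cdot\omega:\rho\in Z,\ x\in X\cap\rho\}$. Then, up to terms which are $O(h^\infty)$,
\[
\|\cE_UW_gw\|_{L^2(X)}\le Ch^{1/2}e^{(\sigma_-+\varepsilon)y}\|w\|,\qquad
\|(\cE_0')^*W_gw\|_{L^2(X)}\le Ch^{1/2}e^{(\sigma_++\varepsilon)y}\|w\|.
\]
If no line of $Z$ meets $X$, both norms are $O(h^\infty)$.
\end{lemma}
\begin{proof}
Use a partition of unity to localize $x$ near a point $x_0$ and $w$ near a line $\rho_0$ of direction $\omega_0$. If $x_0\notin\rho_0$, the result is $O(h^\infty)$ by integration by parts in $\phi$. Otherwise $W_g$ contributes at most $Ce^{y(g(\rho_0)+\varepsilon/3)}$, and the two kernels have modulus at most $Ce^{y(\mp x_0\cdot\omega_0+\varepsilon/3)}$. For fixed $x\cdot\omega_0$, the phase $x\cdot\omega$ has nonzero mixed derivative in $\phi$ and the remaining coordinate. This gives the factor $h^{1/2}$.
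\end{proof}

Suppose $\WF(g)$ is close to a single line of $\A$. Outside $\Omega$, and modulo $O(h^\infty)$, the function $\cE_0g$ is the sum of two pieces, which live on the parts of the lines before and after $\Omega$. We call them the \emph{incoming and outgoing half-beams} with data $g$. Put $V_1=V-V_0$, which is supported in $\overline\Omega$.

\begin{lemma}\label{l:far}
Suppose $u\in H^2_{\rm loc}$ satisfies $(-\Delta+V-\lambda^2)u=F+O(h^\infty)$ locally in $L^2$, with $\supp F\subset\overline\Omega$. Suppose that outside $\Omega$, $u$ is a finite sum of incoming half-beams whose data add up to $g$ and outgoing half-beams whose data add up to $f$. Then
\begin{equation}\label{eq:far}
Sg=S_0f+\frac1{4\pi i}\cE_0'(I-V_1R_V)F+O(h^\infty).
\end{equation}
Moreover,
\begin{equation}\label{eq:two}
S=S_0+\frac1{4\pi i}\cE_0'(V_1-V_1R_VV_1)\cE_0+O(h^\infty).
\end{equation}
\end{lemma}
\begin{proof}
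Call $(4\pi i)^{-1}\cE'(\Delta+\lambda^2)v$ the far field of $v$. By Green's formula it is determined by the values of $v$ near a large circle. By \eqref{eq:S}, $Sg-g$ is the far field of the wave scattered from $\cE g$. Outside a disk, $u-\cE g$ lives on outgoing half-lines. The cutoff argument above therefore shows that the scattered wave is $u-\cE g-R_VF$, modulo $O(h^\infty)$ on compact sets.

The function $v=-R_VF$ solves $(-\Delta+V_0-\lambda^2)v=-(I-V_1R_V)F$, so its far field is the second term on the right of \eqref{eq:far}. The far field of $(\cE_0-\cE)g$ is $(S_0-I)g$. The remaining part $u-\cE_0g$ consists of outgoing half-beams with total data $f-g$. So we must show that the outgoing half-beam with data $f$ has far field $S_0f$.

After subtracting $(\cE_0-\cE)f$, it is enough to show that the outgoing half of $\cE f$ has far field $f$. We may assume that $\omega$ is close to $(1,0)$ on $\WF(f)$. Let $\psi(x_1)$ increase from $0$ to $1$. The far field is $(4\pi i)^{-1}\cE'\chi(x_2)[\Delta,\psi]\cE f$, where $\chi$ is a cutoff equal to $1$ on a large interval. We apply stationary phase in $(x_2,\phi)$. The amplitude does not depend on $x_2$ near the relevant critical points, so only the leading term survives. That term is
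\[
\frac1{4\pi i}\cdot\frac{2\pi}{\lambda\cos\phi}\int(\psi''+2i\lambda\cos\phi\;\psi')\,dx_1\cdot f=f .
\]
This proves \eqref{eq:far}. The same argument with $u=\cE_0g$ and $F=V_1\cE_0g$, for arbitrary $g$, gives \eqref{eq:two}.
\end{proof}

\subsection{Reflection at the boundary}
\begin{proposition}\label{p:par}
There is an elliptic Fourier integral operator $A$, defined microlocally on $\A$ and associated with $\beta^{-1}$, whose kernel is
\begin{equation}\label{eq:A}
A(\phi,\phi_1)=h^{k+2}\Big(\frac{\partial_\phi\partial_{\phi_1}\cH}{2\pi h}\Big)^{1/2}e^{-i\lambda\cH(\phi,\phi_1)}\big(r_0+O(hy^N)\big),\qquad r_0=c_k\frac{\partial_\nu^k(V_2-V_0)}{(\sin\theta)^{k+2}} .
\end{equation}
Here $c_k\neq0$ is a constant, and $r_0$ is evaluated at the point of reflection. The operator $A$ has the following properties.
\begin{enumerate}
\item[(i)] If $\WF(w)$ lies in a compact set of lines of $\A$ which avoid $\Omega_0$, then
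\[
S(I+B)w=(J+A)w+O(h^\infty).
\]
Here $J$ is pseudodifferential, of size $1$ and with principal symbol $1$. The operator $B$ is associated with $\beta$ and has size $h^{k+2}e^{-y\cH}$.
\item[(ii)] Let $\WF(w)$ lie in a compact set of deep lines. Suppose that $g_1=\tau_-$ near this set and that $g_2\ge\tau_+$ on $\overline\A$. Then
\[
\|W_{-g_2}(S-A)W_{g_1}w\|\le Ce^{-\delta y}\|w\|+O(h^\infty).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
We use the geometrical optics construction at a transversal interface; compare \cite{Ta}. We may assume that $\WF(w)$ is close to one line $\rho$. At the entry point of $\rho$, two lines have the same tangential momentum: the entering line $\rho$ and the leaving line $\beta^{-1}\rho$. For either line, and for $U=V_0$ or $V_2$, the map $w\mapsto\cE_Uw|_{\partial\Omega}$ is an elliptic Fourier integral operator near that point. On the boundary, $\partial_\nu\cE_Uw=N_U^\mp\cE_Uw$, with the upper sign for the entering line. The operator $N_U^\mp$ is pseudodifferential, with principal symbol $\mp ih^{-1}\sin\theta$.

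The full symbol of $N_U^\mp$ is found recursively from the Riccati equation in boundary normal coordinates. Subtracting the equations for $V_2$ and $V_0$, we find that the symbol $D$ of $N_{V_2}^\mp-N_{V_0}^\mp$ satisfies
\[
(\mp2ih^{-1}\sin\theta+\partial_\nu+\cdots)D=V_2-V_0 .
\]
The omitted terms are of order zero, up to powers of $y$, and contain no normal derivative of $D$. By Definition \ref{d:V}(ii), the first term of $D$ which does not vanish on $\partial\Omega$ is
\[
(-1)^k(\mp2ih^{-1}\sin\theta)^{-k-1}\partial_\nu^k(V_2-V_0).
\]

Let $v$ be the boundary value of the incoming half-beam with data $w$. We add an outgoing half-beam along $\beta^{-1}\rho$ with boundary value $v_r$. Inside $\Omega$ we take a beam $\cE_{V_2}w'$ along $\rho$ with boundary value $v+v_r$. The normal derivatives match when
\[
v_r=(N_{V_0}^+-N_{V_2}^-)^{-1}(N_{V_2}^--N_{V_0}^-)\,v .
\]
This operator has principal symbol a nonzero constant times $h^{k+2}r_0$. We define $Aw$ to be $S_0$ applied to the data of the outgoing half-beam.

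The phase of $A$ is the critical value of $x\cdot(\omega(\phi_1)-\omega(\phi))$ over $x\in\partial\Omega$ at the point of reflection, which is $-\cH$. The critical point is a nondegenerate minimum. To leading order, and apart from the factors $e^{-yx\cdot\omega}$, both boundary value maps are $(2\pi h/\sin\theta)^{1/2}$ times a unitary operator. This gives \eqref{eq:A}. Note also that $w'$ is obtained from $w$ by a pseudodifferential operator with principal symbol $1$.

For (i), we continue $\cE_{V_2}w'$ to the exit point of $\rho$. It solves the equation along the whole chord, since the chord avoids $\Omega_0$. At the exit point we match its Cauchy data with an outgoing half-beam along $\rho$ and an \emph{incoming} half-beam along $\beta\rho$. By the same computation, the boundary value of the latter is $O(h^{k+2})$ times that of the interior beam. Call its data $Bw$. By \eqref{eq:Htau}, $B$ has size $h^{k+2}e^{y(\tau_-\circ\beta-\tau_+)}=h^{k+2}e^{-y\cH}$. Let $Jw$ be $S_0$ applied to the data of the outgoing half-beam along $\rho$. No further wave is generated. After an $O(h^\infty)$ correction of the Cauchy data, Lemma \ref{l:far} applies with $F=0$ and gives (i).

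For (ii), we make the same construction at the entry point with data $W_{g_1}w$. We then cut the interior beam off where its distance from the entry point is between $2\delta$ and $3\delta$. Up to that distance it stays in $\Omega\setminus\Omega_0$. The error $F$ is the commutator of $\Delta$ with the cutoff, applied to the beam. Lemma \ref{l:herg} gives
\[
\|F\|\le Ch^{-1/2}e^{(-2\delta+\varepsilon)y}\|w\|+O(h^\infty),\qquad\|W_{-g_2}\cE_0'1_\Omega\|\le Ch^{1/2}e^{\varepsilon y}.
\]
Since $\|R_V\|\le h$, part (ii) follows from \eqref{eq:far} with $\varepsilon=\delta/2$.
\end{proof}

\section{A bound for the inverse of the scattering matrix}\label{s:inv}
Let $q$ be the mean of $\log|r_0|$ over $\Gamma_\alpha^+$ with respect to $d\varphi$. A reversed orbit has the same points of reflection and the same values of $\sin\theta$, so the mean over $\Gamma_\alpha^-$ is also $q$. In this section and the next we work on the curve
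\begin{equation}\label{eq:curve}
y=y_\alpha(t):=\frac{(k+2)\log t-q}{L},\qquad\text{on which}\quad h^{k+2}e^{yL}=e^{-q}.
\end{equation}

\begin{proposition}\label{p:inv}
There are a constant $K$ and a set $\cB\subset\R$, with $|\cB\cap[r,r+1]|\to0$ as $r\to\infty$, such that
\[
\|S(t+iy_\alpha(t))^{-1}\|\le t^K\qquad\text{for all large }t\notin\cB .
\]
\end{proposition}

We set $T=-(J^*)^{-1}A^*$, microlocally near the shallow lines. This is an elliptic Fourier integral operator associated with $\beta$. By \eqref{eq:A} and \eqref{eq:curve}, it has size $e^{y(\cH-L)}$.

\subsection{Approximate solutions on an invariant circle}
\begin{lemma}\label{l:circle}
There is a set $\cB$ as in Proposition \ref{p:inv} with the following property. Let $t\to\infty$ through a sequence outside $\cB$. If $\WF(f)$ is contained in $\Gamma_\alpha^+$ or in $\Gamma_\alpha^-$, and $Tf=f+O(h^\infty)$, then $f=O(h^\infty)$.
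\end{lemma}
\begin{proof}
We treat $\Gamma_\alpha^+$. The other circle is handled in the same way, and we take the union of the two exceptional sets.

We first put $T$ in a normal form. Multiply $f$ by $e^{-i\bar\lambda G(\phi)}$, and change the variable from $\phi$ to $\varphi$, acting on half-densities. These operations and their inverses are bounded by powers of $1/h$. We keep the names $f$ and $T$. The kernel of $T$ now contains the exponential $e^{i\bar\lambda\tilde\cH}$, where $\tilde\cH=L+m$, and $\eta$ is the symbol of $\hat\eta=c-hD_\varphi$. Let $e_n=e^{in\varphi}$ and $\eta=c-hn$. For small $|\eta|$, stationary phase gives
\begin{equation}\label{eq:Tn}
Te_n=e^{i(tL+\vartheta-n\alpha)}\,e_n\;e^{i\eta^2\Psi/h}\,e^{ym}\big(a+O(hy^N)\big).
\end{equation}
Here $\Psi$, $m$ and $a$ are smooth real functions of $(\varphi,\eta)$, which we use as coordinates on the graph of $\beta$. Indeed, the critical value of the phase equals $L+c(\varphi-\alpha)$ at $\eta=0$, and its derivative with respect to $hn$ there is $\varphi-\alpha$. The number $\vartheta$ is constant and $a>0$, because the real function $\partial_\nu^k(V_2-V_0)$ does not change sign.

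On $\eta=0$ we have $a=e^{-q}|r_0|$, so $\log a(\cdot,0)$ has mean zero. Since $\alpha/2\pi$ is Diophantine, $\log a(\varphi,0)=\psi(\varphi)-\psi(\varphi-\alpha)$ for some smooth $\psi$. After conjugating by $e^\psi$ we may assume that $a(\varphi,0)=1$.

Since $\WF(f)\subset\{\eta=0\}$, we may cut $T$ off to $|\eta|\le\varepsilon$ for any fixed $\varepsilon>0$. Then $e^{y|m|}\le h^{-C\varepsilon}$. Below, $O(h^{j-})$ means $O(h^{j-\varepsilon'})$, where $\varepsilon'$ can be made as small as we wish by decreasing $\varepsilon$. Suppose that $f$ is not $O(h^\infty)$. After passing to a subsequence and dividing by the norm, we may assume that $\|f\|=1$.

Next we show that $f$ is concentrated on few Fourier modes. Apply $\hat\eta$ to \eqref{eq:Tn}. Differentiating the oscillatory factors gives $\eta-\eta^2\partial_\varphi\Psi$. The function $ae^{ym}$ is constant on $\eta=0$, so applying $hD_\varphi$ to the amplitude gives $e^{ym}\big(O(hy)\,\eta+O(h^2y^N)\big)$. Therefore
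\[
\hat\eta\,T=\tilde T\hat\eta+O(h^{2-}),
\]
where $\tilde T$ is obtained from $T$ by multiplying the amplitude by $1-\eta\,\partial_\varphi\Psi$, up to an error $O(h^{1-})$. Near $\eta=0$, where the cutoff equals $1$, the operator $T^*\tilde T$ is pseudodifferential. Modulo $O(h^{1-})$, its symbol is
\[
e^{2ym}(1+O(\eta))=e^{\eta\mu},\qquad\mu=2y\,\frac m\eta+O(1).
\]
The function $\mu$ is real, and $\mu\ge y/C$ by Lemma \ref{l:sign}(i). Write $e^{\eta\mu}-1=\eta\,e$. For $|\eta|\le\varepsilon$ and $y$ large we have $e\ge(1-e^{-\varepsilon\mu})/\varepsilon\ge1$. Using $Tf=f+O(h^\infty)$ and the sharp G\aa rding inequality, we obtain
\begin{align*}
O(h^\infty)&=\langle\hat\eta\,Tf,Tf\rangle-\langle\hat\eta f,f\rangle\\
&=\re\langle\Op(e)\hat\eta f,\hat\eta f\rangle+O(h^{1-})\|\hat\eta f\|+O(h^{2-})\\
&\ge\tfrac12\|\hat\eta f\|^2-O(h^{1-})\|\hat\eta f\|-O(h^{2-}).
\end{align*}
If $\varepsilon$ is small enough, it follows that
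\begin{equation}\label{eq:conc}
\|\hat\eta f\|\le h^{0.99},\qquad\|T\|\le h^{-0.01}.
\end{equation}

Finally we compare $T$ with the diagonal unitary operator $T_0e_n=e^{i(tL+\vartheta-n\alpha)}e_n$. On the modes with $|\eta|\le h^{3/4}$, the remaining factors in \eqref{eq:Tn} equal $1+O(h^{1/2})$ in every $C^j$ norm with respect to $\varphi$. Expanding them in Fourier series, we see that $T-T_0$ has norm $O(h^{1/2})$ on these modes. By \eqref{eq:conc}, the part of $f$ on the other modes has norm at most $h^{0.24}$. Hence
\begin{equation}\label{eq:T0}
\|(I-T_0)f\|\le Ch^{0.23}.
\end{equation}
Define
\[
\cB=\big\{t:\ |e^{i(tL+\vartheta-n\alpha)}-1|<t^{-0.1}\ \text{for some integer $n$ with }|n-ct|\le t^{0.05}\big\}.
\]
On $[r,r+1]$ there are $O(r^{0.05})$ relevant integers, and each contributes a set of measure $O(r^{-0.1})$. So $|\cB\cap[r,r+1]|\to0$. By \eqref{eq:conc}, the part of $f$ on the modes $|n-ct|\le t^{0.05}$, that is $|\eta|\le h^{0.95}$, has norm at least $1/2$. For $t\notin\cB$ this gives $\|(I-T_0)f\|\ge h^{0.1}/2$, which contradicts \eqref{eq:T0}.
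\end{proof}

\subsection{Proof of Proposition \ref{p:inv}}
Suppose that no $K$ works. Since $S-I$ is compact, there are a sequence $t\to\infty$ outside $\cB$ and functions $f$ with
\[
\|f\|=1,\qquad S^*f=O(h^\infty).
\]
By Lemma \ref{l:apriori}, $f$ is $O(h^\infty)$ on the modes $|n|>C/h$. We shall show that $f=O(h^\infty)$, which is a contradiction.

\medskip
\noindent\emph{Step 1: shallow lines off the two circles.} Pairing Proposition \ref{p:par}(i) with $f$ gives
\begin{equation}\label{eq:Tf}
f=Tf+O(h^\infty)\qquad\text{microlocally near every shallow line.}
\end{equation}
Let $s(\rho)\in[-\infty,0]$ be the infimum of the numbers $\sigma$ such that $\|\Op(\chi)f\|=O(e^{\sigma y})$ for some $\chi\in C_c^\infty$ with $\chi(\rho)\ne0$. The operator $T$ is elliptic of size $e^{y(\cH-L)}$, so \eqref{eq:Tf} gives $s(\beta\rho)=s(\rho)+\cH(\rho)-L$ for shallow $\rho$. By \eqref{eq:m}, for $n\ge1$,
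\[
s(\beta^n\rho)=s(\rho)+\sum_{j=0}^{n-1}m(\beta^j\rho)+O(1),\qquad s(\beta^{-n}\rho)=s(\rho)-\sum_{j=1}^{n}m(\beta^{-j}\rho)+O(1).
\]
By Lemma \ref{l:sign}, the first sum tends to $+\infty$ if $\eta(\rho)>0$, and the second tends to $-\infty$ if $\eta(\rho)<0$. Since $s\le0$, in both cases $s(\rho)=-\infty$. The argument also applies to the deep lines close to $\Gamma^\pm_{\alpha_*}$, on which $\cH-L$ is cohomologous to $\ell-L\ge2\delta$, as long as their orbits avoid $\Omega_0$. To have such lines available, we choose $\alpha_*$ from the start so that all lines outside $\A_{\alpha_{**}}$ avoid $\Omega_0$, for some $\alpha_{**}\in\cD$ with $\alpha_{**}>\alpha_*$. Then $s=-\infty$ on an open set containing all shallow lines off $\Gamma_\alpha^\pm$. By compactness, $\WF(f)$ does not meet that open set.

\medskip
\noindent\emph{Step 2: the two circles.} By Step 1, the part of $f$ microlocalized near $\Gamma_\alpha^\pm$ has wavefront set in $\Gamma_\alpha^\pm$, and it satisfies $Tf=f+O(h^\infty)$ globally. By Lemma \ref{l:circle} it is $O(h^\infty)$. Consequently
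\[
f=f_d+f_n+O(h^\infty),
\]
where $\WF(f_d)$ is a compact set of deep lines, and $\WF(f_n)$ consists of lines which are tangent to $\partial\Omega$ or miss $\overline\Omega$.

\medskip
\noindent\emph{Step 3: the remaining lines.} Fix a small $\varepsilon>0$. Choose $g\in C_c^\infty$ with $g=\tau_+$ near $\overline{\A_{\alpha_*}}$ and $\tau_+\le g\le\tau_++\varepsilon$ on $\overline\A$. In this step we omit terms which are $O(h^\infty)$.

Take $w=W_g^2f_n$. Since $S_0$ has principal symbol $1$, we have $\langle S_0w,f\rangle=(1+o(1))\|W_gf_n\|^2$. On a tangent line, $\tau_-=\tau_+$. So Lemma \ref{l:herg} gives
\[
\|\cE_0w\|_{L^2(\Omega)}\le Ch^{1/2}e^{2\varepsilon y}\|W_gf_n\|,\qquad\|(\cE_0')^*f\|_{L^2(\Omega)}\le Ch^{1/2}e^{\varepsilon y}\|W_gf\|.
\]
From \eqref{eq:two} and $\langle Sw,f\rangle=O(h^\infty)$ we conclude that
\begin{equation}\label{eq:fn}
\|W_gf_n\|\le Ch\,e^{3\varepsilon y}\|W_gf\| .
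\end{equation}

Next let $g_1=\tau_-$ near $\overline{\A_{\alpha_*}}$. By \eqref{eq:Htau}, $W_{-g}AW_{g_1}$ is elliptic of size $h^{k+2}$ on the deep lines. So there is a $w$, with wavefront set in a compact set of deep lines, such that
\[
W_{-g}AW_{g_1}w=W_gf_d,\qquad\|w\|\le Ch^{-k-2}\|W_gf_d\|\le Ce^{yL}\|W_gf_d\|.
\]
Then $\langle AW_{g_1}w,f\rangle=\|W_gf_d\|^2$, while $\langle SW_{g_1}w,f\rangle=O(h^\infty)$. Proposition \ref{p:par}(ii) gives
\begin{equation}\label{eq:fd}
\|W_gf_d\|\le Ce^{(L-\delta)y}\|W_gf\| .
\end{equation}
We have $L<\delta$, and $he^{3\varepsilon y}\to0$ if $\varepsilon$ is small. Adding \eqref{eq:fn} and \eqref{eq:fd} shows that $W_gf=O(h^\infty)$, and hence $f=O(h^\infty)$. \qed

\section{Asymptotics of the scattering determinant}\label{s:det}
\begin{proposition}\label{p:det}
As $t\to\infty$ outside $\cB$, with $y=y_\alpha(t)$,
\[
\log|\det S(t+iy)|=\frac{ty}{2\pi}\Big(\int_{\A_\alpha}(\ell-L)\,d\rho+o(1)\Big).
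\]
\end{proposition}
\begin{proof}
We multiply $S$ by weights so that most of its singular values are of order one. Proposition \ref{p:inv} controls the others.

The circles $\Gamma_{\alpha_*}^\pm$ and $\Gamma_\alpha^\pm$, and the two components of $\partial\A$, cut $T^*S^1$ into four open sets. These are the set $Z_0$ of deep lines, $Z_1=\A_\alpha\setminus\overline{Z_0}$, $Z_2=\A\setminus\overline{\A_\alpha}$, and the set $Z_3$ of lines missing $\overline\Omega$. Given $\varepsilon>0$, choose $\psi\in C_c^\infty(T^*S^1;[0,1])$ equal to $1$ near the six circles, with support of area at most $\varepsilon$. Put $\cK=\{\psi\le1/2\}$.

Let $\mathcal X$ be the spectral subspace of $\Op(\psi)$ for $(-\infty,1/2]$. Its codimension is at most $4\|\Op(\psi)\|_{\rm HS}^2\le C\varepsilon/h$. Unit vectors of $\mathcal X$ have wavefront set in $\cK$, uniformly.

Choose $\chi\in C_c^\infty(Z_1\cup Z_2)$ equal to $1$ near $\cK\cap(Z_1\cup Z_2)$, and set $Q=I+B\Op(\chi)$. Since $\cH>0$, we have $\|Q-I\|=O(h^2)$ and $\|Q-I\|_{\rm tr}=O(h)$. Thus $\det Q=1+O(h)$.

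Subtracting a constant from $\gamma$ on the shallow strips does not change $m$. We choose the constant so large that $-\gamma\ge\tau_+$ there. We now take real $g_1,g_2\in C_c^\infty$ such that, near $\cK\cup\beta^{-1}(\cK\cap\A)$,
\[
g_1=-\gamma,\quad g_2=-\gamma+\max(m,0)\quad\text{on }Z_0\cup Z_1\cup Z_2,\qquad g_1=g_2=0\quad\text{on }Z_3 .
\]
On $Z_0$ these formulas read $g_1=\tau_-$ and $g_2=\tau_+-L$. We can arrange that $g_2\ge\tau_+-L$ on all of $\overline\A$, and that $g_1$ and $g_2$ are bounded independently of $\varepsilon$. By \eqref{eq:mean},
\begin{equation}\label{eq:g}
\int(g_2-g_1)\,d\rho=\int_{\A_\alpha}(\ell-L)\,d\rho+O(\varepsilon).
\end{equation}

Consider $\tilde S=W_{-g_2}SQW_{g_1}$. By \eqref{eq:m} and \eqref{eq:curve}, the weighted operator $W_{-g_2}AW_{g_1}$ has size $e^{y\min(m,0)}$, where $m$ is evaluated at the output point. The operator $W_{-g_2}JW_{g_1}$ has size $e^{-y\max(m,0)}$. Split $w\in\mathcal X$ into its parts in the four zones.
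\begin{itemize}
\item On $Z_0$, the term containing $A$ is elliptic of size $1$. The rest is $O(e^{(L-\delta)y})$, by Proposition \ref{p:par}(ii) applied with a weight equal to $g_2+L$ near $\overline\A$.
\item On $Z_1$, Proposition \ref{p:par}(i) applies. The term containing $A$ is elliptic of size $1$, and the term containing $J$ is $o(1)$.
\item On $Z_2$, the term containing $J$ is elliptic of size $1$, and the term containing $A$ is $o(1)$.
\item On $Z_3$, $\tilde S$ acts as $I+o(1)$, by \eqref{eq:two} and Lemmas \ref{l:apriori} and \ref{l:herg}.
\end{itemize}
The zones are invariant, so the four main terms have disjoint wavefront sets. It follows that
\[
C_\varepsilon^{-1}\|w\|\le\|\tilde Sw\|\le C_\varepsilon\|w\|,\qquad w\in\mathcal X,
\]
when $h$ is small. By the min-max principle, all but $C\varepsilon/h$ singular values of $\tilde S$ lie in $[C_\varepsilon^{-1},C_\varepsilon]$.

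By Lemma \ref{l:apriori} and Proposition \ref{p:inv}, all singular values of $\tilde S$ lie in $[h^{K'},h^{-K'}]$, with $K'$ independent of $\varepsilon$. Also, $\tilde S-I$ is the sum of an operator of rank $O(1/h)$ and one of trace norm $O(h^\infty)$. So, apart from $O(1/h)$ of them, the logarithms of the singular values have a bounded sum of absolute values. Therefore
\[
\big|\log|\det\tilde S|\big|\le C\varepsilon h^{-1}\log(1/h)+O_\varepsilon(h^{-1}).
\]
On the other hand, \eqref{eq:detW} gives
\[
\log|\det\tilde S|=\log|\det S|-\frac{y}{2\pi h}\Big(\int(g_2-g_1)\,d\rho+o(1)\Big).
\]
We combine these with \eqref{eq:g}, let $t\to\infty$, and then let $\varepsilon\to0$.
\end{proof}

\section{Counting the resonances}\label{s:count}
Let $t_j+iy_j$ be the zeros of $\det S$ with $t_j>1$ and $y_j>0$, repeated according to multiplicity. Set
\[
M_\alpha=\frac{k+2}{L_\alpha},\qquad u(\alpha)=\int_{\A_\alpha}(M_\alpha\ell-k-2)\,d\rho,\qquad d(\alpha)=\frac1{8\pi^2}\int_{\A_\alpha}\ell\,d\rho .
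\]

\begin{lemma}\label{l:jensen}
For each $M$ there are $O(r^2)$ zeros with $t_j\le r$ and $y_j\le M\log(1+t_j)$. For $\chi\in C_c^\infty((0,\infty))$,
\begin{equation}\label{eq:jensen}
\sum_j\chi\Big(\frac{t_j}r\Big)\Big(M_\alpha-\frac{y_j}{\log r}\Big)_+=\frac{r^2}{4\pi^2}\,u(\alpha)\int_0^\infty X\chi(X)\,dX+o(r^2).
\end{equation}
\end{lemma}
\begin{proof}
For $t_0$ comparable to $r$, consider
\[
v(z)=\frac{\log|\det S(t_0+z\log r)|}{r\log r}
\]
on the rectangle $|\re z|<3$, $0<\im z<M+3$. By Lemma \ref{l:apriori}, $v$ is subharmonic and bounded above. The same lemma gives an $\varepsilon_0>0$ such that $\det S\neq0$ and $|v|\le1$ for $\im z\le\varepsilon_0$.

We apply the Riesz representation theorem on the smaller rectangle $|\re z|\le1$, $\varepsilon_0/2\le\im z\le M+1$. There $v$ is the sum of a bounded function and the logarithmic potential of a measure of bounded mass. So this rectangle contains $O(r\log r)$ zeros, which gives the first assertion. Moreover $v$ is bounded in $L^2$ of the rectangle, and in $L^2$ of any graph of bounded slope inside it. All the bounds are uniform in $t_0$ and $r$.

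Now apply Green's formula to $\log|\det S|$ and $\Theta=\chi(t/r)(y_\alpha(t)-y)$ in the region $1<y<y_\alpha(t)$. Near $y=1$ the function $\log\det S$ is holomorphic and bounded, so the lower boundary contributes $O(r\log r)$. Since $\Delta\Theta=O(r^{-2}\log r)$, the area integral of $\log|\det S|\,\Delta\Theta$ is $O(\log^3r)$. On the upper boundary $\Theta=0$. We obtain
\[
2\pi\sum_j\chi(t_j/r)\big(y_\alpha(t_j)-y_j\big)_+=\int\chi(t/r)\big(1+y_\alpha'(t)^2\big)\log|\det S(t+iy_\alpha(t))|\,dt+O(r\log r).
\]
By the $L^2$ bound along the curve and the Cauchy--Schwarz inequality, the set $\cB$ contributes $o(r^2\log r)$ to the integral. Outside $\cB$, Proposition \ref{p:det} gives $\log|\det S|=(2\pi)^{-1}t\log t\,(u(\alpha)+o(1))$. Finally $y_\alpha(t_j)=M_\alpha\log r+O(1)$ on the support of $\chi(t_j/r)$. Dividing by $2\pi\log r$ gives \eqref{eq:jensen}.
\end{proof}

Write $\underline n(M)$ and $\overline n(M)$ for the lower and upper limits of $r^{-2}n_V(M;r)$.

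\begin{lemma}\label{l:sandwich}
Let $\alpha'<\alpha$ be small elements of $\cD$. Then $M_{\alpha'}>M_\alpha$, and
\[
\overline n(M)\le d(\alpha')\quad\text{for }M<M_\alpha,\qquad\underline n(M)\ge d(\alpha)\quad\text{for }M>M_{\alpha'} .
\]
\end{lemma}
\begin{proof}
Let $Z=\A_{\alpha'}\setminus\A_\alpha$. By Lemma \ref{l:sign}(i) and \eqref{eq:mean}, used for both $\alpha$ and $\alpha'$,
\[
\int_Z(M_\alpha\ell-k-2)\,d\rho<0<\int_Z(M_{\alpha'}\ell-k-2)\,d\rho .
\]
Hence $M_{\alpha'}>M_\alpha$, and
\[
8\pi^2d(\alpha)\le\frac{u(\alpha')-u(\alpha)}{M_{\alpha'}-M_\alpha}\le8\pi^2d(\alpha').
\]
For every real $Y$, the quotient $\big((M_{\alpha'}-Y)_+-(M_\alpha-Y)_+\big)/(M_{\alpha'}-M_\alpha)$ lies between $1_{\{Y\le M_\alpha\}}$ and $1_{\{Y<M_{\alpha'}\}}$. We subtract the formulas \eqref{eq:jensen} for $\alpha'$ and $\alpha$, and let $\chi$ approximate the indicator function of $[\varepsilon,1]$ from above or from below. The zeros with $t_j\le\varepsilon r$ number $O(\varepsilon^2r^2)$, and $\log(1+|\lambda|)=\log r+O_\varepsilon(1)$ for the others. Letting $\varepsilon\to0$ proves the lemma.
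\end{proof}

\begin{proof}[Proof of Theorem \ref{t:exact}]
The function $d$ is monotone on $\cD$. With countably many exceptions, each $\alpha\in\cD$ is therefore a point of continuity of $d$ and a limit of points of $\cD$ from both sides. For such an $\alpha$, choose $\alpha_1>\alpha_2>\alpha>\alpha_3>\alpha_4$ in $\cD$. Lemma \ref{l:sandwich} gives
\[
d(\alpha_1)\le\underline n(M_\alpha)\le\overline n(M_\alpha)\le d(\alpha_4).
\]
Now let $\alpha_1$ and $\alpha_4$ tend to $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:weyl}]
Describe a line by its entry point $s$ and its angle $\theta$ with the boundary. Then $d\rho=\sin\theta\,d\theta\,ds$, and $\ell\sim2\theta/\kappa$ as $\theta\to0$. By Theorem \ref{t:kam} and \eqref{eq:Lalpha}, the angle on $\Gamma_\alpha^+$ satisfies
\[
\theta_\alpha(s)\sim\frac{\alpha\Lambda}{4\pi}\kappa^{1/3}\sim\frac{L_\alpha\Lambda}{2|\partial\Omega|}\kappa^{1/3},
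\]
uniformly in $s$. The two components of $\A\setminus\A_\alpha$ contribute equally, so
\[
\int_{\A\setminus\A_\alpha}\ell\,d\rho\sim2\int_{\partial\Omega}\frac{2\theta_\alpha^3}{3\kappa}\,ds\sim\frac{L_\alpha^3\Lambda^3}{6|\partial\Omega|^2}.
\]
Since $\int_\A\ell\,d\rho=2\pi|\Omega|$, we get
\[
d(\alpha)=\frac{|\Omega|}{4\pi}-\frac{(k+2)^3\Lambda^3}{48\pi^2|\partial\Omega|^2}\,M_\alpha^{-3}(1+o(1)).
\]
The set $\cD$ has density one at $0$. So by \eqref{eq:Lalpha}, for each large $M$ we can choose $\alpha_1>\alpha_2>\alpha_3>\alpha_4$ in $\cD$ with $M_{\alpha_2}<M<M_{\alpha_3}$, and with $M_{\alpha_i}/M\to1$ as $M\to\infty$. By Lemma \ref{l:sandwich}, $\underline n(M)$ and $\overline n(M)$ lie between $d(\alpha_1)$ and $d(\alpha_4)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:inv}]
The first statement is immediate from Theorem \ref{t:weyl}. H\"older's inequality gives $\Lambda^3\le4\pi^2|\partial\Omega|$. By the isoperimetric inequality,
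\[
\Lambda^3|\partial\Omega|^{-2}\le4\pi^2(4\pi|\Omega|)^{-1/2},
\]
with equality exactly when $\Omega$ is a disk. For a given $k$, the resonances determine both sides.
\end{proof}

\end{document}
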